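\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cc}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}

\title{A square-root law for counting mapping classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count non-generic mapping classes in arbitrary Cayley graphs. For every finite generating set of the mapping class group, we show that the finite-order elements, the multitwists, the commutators and each noncentral conjugacy class grow with exactly half the exponent of the group. The upper bounds hold in every finitely generated subgroup, are uniform over conjugacy classes, and lose only a polynomial factor. They come from a single inequality: in a product of balls, the number of tuples that occur as the boundary monodromy of a surface bundle over a fixed oriented base is at most a polynomial times the square root of the number of all tuples. For symmetric random walks, the same sets are visited with a probability that decays at the rate of the spectral radius.
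\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Lattice point counting}
Our aim is to measure how rare the exceptional elements of a mapping class group are. Let $S$ be a connected orientable surface of finite type whose complexity $\xi(S)$, the number of curves in a pants decomposition, is at least $2$. Let $G=\Mod(S)$. Every proper isometric action of $G$ exhausts it by finite balls, and one may ask how many elements of a given kind these contain.

For the action on Teichm\"uller space, Athreya, Bufetov, Eskin and Mirzakhani \cite{ABEM} showed that a ball of radius $R$ contains about $e^{hR}$ lattice points, where $h=2\xi(S)$. Maher \cite{Ma} showed that almost all of them are pseudo-Anosov. The others were counted by Dowdall and Masur.

\begin{theorem}[Dowdall--Masur \cite{DM}]\label{thm:DM}
Let $S$ be closed. The numbers of finite-order elements and of multitwists in a Teichm\"uller ball of radius $R$ are both $e^{hR/2+o(R)}$. The number of reducible elements is $e^{(h-1)R+o(R)}$.
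\end{theorem}

Han \cite{Ha1,Ha2} found the exponent $h/2$ for several kinds of conjugacy classes, and Dowdall and Masur ask whether every nontrivial class behaves in this way. These proofs rest on features of the Teichm\"uller metric, such as its product regions, its volume growth and the behavior of its geodesics in subsurfaces.

None of these tools is available for an arbitrary word metric, and much less is known there. Genericity of pseudo-Anosovs in every Cayley graph was proved only recently by Choi \cite{Ch}, and exponential genericity by Ding and Yang \cite{DY}. These results do not identify the exponent of any exceptional set.

We show that the factor $1/2$ holds for every generating set. Given a finite symmetric generating set, let $B(n)$ be the ball of radius $n$ and let $\lambda=\lim|B(n)|^{1/n}$.

\begin{theorem}\label{thm:main}
Let $\cZ\subset G$ be one of the following sets:
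\begin{enumerate}
\item the finite-order elements;
\item the multitwists;
\item the elements whose Nielsen--Thurston decomposition has no pseudo-Anosov component;
\item the conjugacy class of a noncentral element;
\item the products of $q$ commutators, for a fixed $q\ge1$.
\end{enumerate}
For every finite symmetric generating set of $G$ there is a constant $C$ such that, for all large $n$,
\[
C^{-1}n^{-2}\,|B(n)|^{1/2}\ \le\ |\cZ\cap B(n)|\ \le\ Cn^{C}\,|B(n)|^{1/2}.
\]
In particular $\cZ$ has growth rate exactly $\sqrt\lambda$.
\end{theorem}

\begin{remark}\label{rem:subgroups}
The upper bound holds for the balls of every finitely generated subgroup $\Gamma<G$, in any of its own word metrics and however distorted it is. It therefore applies to Torelli groups in genus at least $3$, to handlebody groups and to braid groups. By Bridson's embedding theorem \cite{Br} it also applies to every finitely generated group that virtually embeds in a right-angled Artin group. The lower bound holds when $\Gamma$ contains two independent pseudo-Anosovs and $\cZ$ contains an infinite conjugacy class of $\Gamma$.

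There is no such universal ratio of exponents for the reducible elements. Their ratio is always less than $1$ by \cite{DY}, but it tends to $1$ as larger and larger balls of a curve stabilizer are added to the generators.
\end{remark}

The upper bounds follow from a general theorem about surface bundles. Let $F$ be a compact connected oriented surface with boundary components $\partial_1,\dots,\partial_k$, where $k\ge1$. We say that $(\phi_1,\dots,\phi_k)\in G^k$ \emph{bounds $F$} if some homomorphism $\pi_1F\to G$ sends each $\partial_j$, with its boundary orientation, to the conjugacy class of $\phi_j$. Equivalently, the $\phi_j$ are the boundary monodromies of an $S$--bundle over $F$. For $A\subset G$ let $A^n$ be the set of products of $n$ elements of $A$.

\begin{theorem}[Square-root law]\label{thm:law}
For every such $F$ and all finite sets $A_1,\dots,A_k\subset G$ there is a constant $C$ with the following property. For all $n_1,\dots,n_k\ge1$, with sum $n$,
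\[
\#\big\{(\phi_1,\dots,\phi_k)\in A_1^{n_1}\times\dots\times A_k^{n_k}\text{ bounding }F\big\}\ \le\ Cn^C\prod_{j=1}^k|A_j^{n_j}|^{1/2}.
\]
\end{theorem}

Taking $F$ to be an annulus controls all conjugacy classes at once.

\begin{corollary}\label{cor:classes}
For every finite $A\subset G$ there is a constant $C$ such that for all $n\ge1$
\[
\sum_{\cK}|\cK\cap A^n|^2\le Cn^C|A^n|,
\]
where $\cK$ runs over the conjugacy classes of $G$. Hence a union of $N$ classes meets $A^n$ in at most $(Cn^CN|A^n|)^{1/2}$ elements.
\end{corollary}

The annulus also gives a sharp interpolation between half growth and full growth, comparable to the general upper bound in \cite{DM}.

\begin{corollary}\label{cor:interpolate}
Fix a finite symmetric generating set of $G$. There is an $m_0$ such that, uniformly for $m_0\le m\le n$, the number of elements of $B(n)$ that are conjugate into $B(m)$ is $\lambda^{(n+m)/2+o(n)}$.
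\end{corollary}

Our proof allows weights, and so it gives exact rates for random walks.

\begin{theorem}\label{thm:walk}
Let $\eta$ be a finitely supported symmetric probability measure on $G$, with spectral radius $r=\lim\eta^{*2n}(1)^{1/2n}$. Let $\cZ$ be as in Theorem~\ref{thm:main}. Then $\eta^{*n}(\cZ)\le Cn^Cr^n$ for some $C$ and all $n\ge1$. If $\cZ$ meets the group generated by the support of $\eta$, then $\limsup\eta^{*n}(\cZ)^{1/n}=r$.
\end{theorem}

The closest earlier results for word metrics concern negatively curved situations. Parkkonen and Paulin \cite{PP} raised the problem of the growth of a conjugacy class, and proved that infinite classes in non-elementary hyperbolic groups have half the exponent. They note that this fails for general groups. Arzhantseva, Cashen and Tao \cite{ACT} obtained half the exponent for high powers of strongly contracting elements. Chakraborty, Choi and Nag \cite{CCN} found the order of growth of the elements of given commutator length in hyperbolic groups.

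\subsection{Heuristics and obstacles}
Conjugating a fixed element by $B(n/2)$ should produce about $|B(n)|^{1/2}$ elements of $B(n)$, and this gives the lower bound. In a hyperbolic group every conjugate in $B(n)$ arises in this way, up to a bounded error in the radius. Dowdall and Masur observed that this fails in Teichm\"uller space because of commuting subsurfaces. Example~\ref{ex:distant} shows the same failure for word metrics.

There is a second obstacle. A generator may make progress in several disjoint subsurfaces at once, and may do so only when the movements in these subsurfaces are correlated in a special way. So there is no evident way to divide word length among subsurfaces. The distance formula does this only up to a multiplicative error, which destroys the exponent.

\subsection{Paired tuples}
We avoid both obstacles by never estimating a length sharply. Instead we show that a word for an exceptional element contains all of its information twice. We cut the word into boundedly many subwords, called \emph{windows}. Up to bounded corrections, the value of each window is a product of boundedly many \emph{factors}, and each factor occurs in at least two different windows. We call such a tuple of values \emph{paired}.

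A group element has only polynomially many factors. Because of this, a form of the Cauchy--Schwarz inequality shows that paired tuples fill at most the square root of any product of finite sets, up to a polynomial. This is why the generating set plays no role.

In a free group the repeated factors are the letters of a Wicks form \cite{Wi,Cu}, and there are approximate versions in hyperbolic groups \cite{Ol,CCN}. In $G$ the factors do not appear as subwords, since factors supported in different subsurfaces may be interleaved.

\subsection{Summary of the proof of the upper bound}
Bestvina, Bromberg and Fujiwara \cite{BBF} embed $G$ in a finite product of hyperbolic spaces. In each of these we cut a finite cover of $F$ along a nearly shortest system of arcs, in the spirit of \cite{Ol}. This shows that almost every point of the geodesic determined by $\phi_j$ is passed a second time, in the opposite direction, by a translate of one of the words. The reversal of direction lets us put the two passages in different windows with boundedly many cuts.

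We then approximate the endpoints of all these translated windows by one finite median graph \cite{Bo2}. The product structure of multicurve stabilizers shows that parallel edges of this graph represent the same group element, up to bounded error. These elements are the factors. Finally, the rapid decay property \cite{BM} reassembles the sets in which the windows lie into a single ball.

\subsection{Questions}
The polynomial in Theorem~\ref{thm:law} is necessary (Example~\ref{ex:poly}), but it may be removable in the most important cases.

\begin{question}
For every generating set of $G$, are the finite-order elements and each noncentral conjugacy class counted by $\lambda^{n/2}$ up to a bounded factor?
\end{question}

Our proof covers all proper cobounded actions on geodesic spaces (Remark~\ref{rem:geometric}). It does not cover the Teichm\"uller metric, in which Dehn twists are exponentially distorted, so it does not reprove Theorem~\ref{thm:DM}.

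\begin{question}
Does Theorem~\ref{thm:law} hold for Teichm\"uller balls? Does it hold for finite subsets of $\mathrm{Out}(F_N)$?
\end{question}

\subsection{Outline}
The lower bounds are proved in \S\ref{sec:lower}, and \S\ref{sec:examples} gives examples. In \S\ref{sec:background} we state the results we quote, and in \S\ref{sec:prelim} we study intervals and rectangles in $G$. The windows are chosen in \S\ref{sec:twice} and shown to be paired in \S\ref{sec:paired}. Paired tuples are counted in \S\ref{sec:count}, and \S\ref{sec:upper} completes the proofs.

\section{Lower bounds}\label{sec:lower}
The lower bounds follow from a standard extension argument. The curve graph $\cc(S)$ is $\delta$--hyperbolic and pseudo-Anosovs act on it loxodromically \cite{MM1}; see \S\ref{sec:hyp} for our conventions. The action is acylindrical \cite{Bo1}: for each $\epsilon$ there are $D$ and $N$ such that, for any two points at distance at least $D$, at most $N$ elements move both by at most $\epsilon$. Fix a vertex $o$ and write $(x|y)$ for the Gromov product at $o$. Write $|g|$ for a fixed word length on $G$.

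\begin{lemma}\label{lem:mult}
Let $f$ be pseudo-Anosov and $K\ge0$. For every sufficiently large $l$ there is a $C$ such that each $\phi\in G$ equals $gf^l\psi f^{-l}g^{-1}$ for at most $C(1+|\phi|)^2$ pairs $(g,\psi)$ satisfying
\[
(g^{-1}o\,|\,f^lo)\le K\quad\text{and}\quad(y\,|\,\psi y)\le K,\qquad\text{where }y=f^{-l}g^{-1}o.
\]
\end{lemma}
\begin{proof}
By the first inequality, $[y,o]$ passes within $K+\delta$ of $f^{-l}o$. By the second, $[y,\psi y]$ passes within $K+\delta$ of $o$, and $[y,o]$ lies in its $(K+\delta)$--neighborhood. Translate by $gf^l$. Then any geodesic $[o,\phi o]$ has vertices within $\epsilon=2K+2\delta+1$ of $go$ and of $gf^lo$.

On a fixed geodesic there are $O((1+|\phi|)^2)$ pairs of vertices. If $g$ and $g'$ give the same pair, then $g^{-1}g'$ moves $o$ and $f^lo$ by at most $2\epsilon$. For large $l$, acylindricity bounds the number of such elements. Finally, $g$ and $\phi$ determine $\psi$.
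\end{proof}

The first inequality in the lemma implies
\begin{equation}\label{eq:deep}
(y\,|\,f^{-l}o)=|o-f^lo|-(g^{-1}o\,|\,f^lo)\ge|o-f^lo|-K.
\end{equation}
This tends to infinity with $l$, uniformly in $g$.

\begin{theorem}\label{thm:lower}
Let $\Gamma<G$ contain two independent pseudo-Anosovs, and let $B(n)$ be the balls for a finite symmetric generating set of $\Gamma$.
\begin{enumerate}
\item For each infinite conjugacy class $\cK$ of $\Gamma$ there is a $C$ such that $|\cK\cap B(n)|\ge C^{-1}n^{-2}|B(n)|^{1/2}$ for all large $n$.
\item There are $C$ and $m_0$ such that, for $m_0\le m\le n$, at least $C^{-1}n^{-2}|B(n)|^{1/2}|B(m)|^{1/2}$ elements of $B(n)$ are conjugate in $\Gamma$ into $B(m)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $\psi\in\cK$. The pointwise stabilizer of the fixed points of two independent pseudo-Anosovs is finite. Since $\cK$ is infinite, $\psi$ therefore cannot fix the fixed points of every pseudo-Anosov in $\Gamma$. Choose a pseudo-Anosov $f_1\in\Gamma$ whose repelling point is moved by $\psi_1=\psi$. Conjugate $(f_1,\psi_1)$ in $\Gamma$ to a pair $(f_2,\psi_2)$ so that $f_1$ and $f_2$ have different attracting points. There is then a $K_0$ such that, for all $l\ge0$ and all $z\in\cc(S)$,
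\[
\max_a\,(f_a^{-l}o\,|\,\psi_af_a^{-l}o)\le K_0\qquad\text{and}\qquad\min_a\,(z\,|\,f_a^lo)\le K_0.
\]

Fix a large $l$. For $g\in\Gamma$ choose $a$ with $(g^{-1}o|f_a^lo)\le K_0$, and put $y=f_a^{-l}g^{-1}o$. By \eqref{eq:deep}, both $(y|f_a^{-l}o)$ and $(\psi_ay|\psi_af_a^{-l}o)$ exceed $K_0+2\delta$. Hyperbolicity then gives $(y|\psi_ay)\le K_0+2\delta$, so Lemma~\ref{lem:mult} applies.

For a suitable constant $c$, the elements $gf_a^l\psi_af_a^{-l}g^{-1}$ with $g\in B(\lfloor n/2\rfloor-c)$ lie in $\cK\cap B(n)$. Each arises $O(n^2)$ times. Submultiplicativity gives $|B(n)|=O(|B(\lfloor n/2\rfloor-c)|^2)$, and (1) follows.

(2) Take pairwise independent pseudo-Anosovs $f_1,\dots,f_4\in\Gamma$. There is a $K_0$ such that, for each $z$ and each $l\in\mathbb Z$, we have $(z|f_a^lo)>K_0$ for at most one $a$. Call $\psi$ \emph{long} if $|o-\psi o|>2K_0+3\delta$.

Fix a large $l$. Given $g$ and a long $\psi$, choose $a$ so that
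\[
(g^{-1}o\,|\,f_a^lo),\quad(\psi o\,|\,f_a^{-l}o),\quad(\psi^{-1}o\,|\,f_a^{-l}o)
\]
are all at most $K_0$, and put $y=f_a^{-l}g^{-1}o$. By \eqref{eq:deep} we have $(y|\psi^{\pm1}o)\le K_0+\delta$. Thus
\[
(\psi y\,|\,\psi o)=|o-\psi o|-(y\,|\,\psi^{-1}o)>K_0+2\delta.
\]
Together with the bound on $(y|\psi o)$, this forces $(y|\psi y)\le K_0+2\delta$. So Lemma~\ref{lem:mult} applies again.

Fix $u\in\Gamma$ with $|o-uo|>4K_0+6\delta$. For every $\psi$, one of $\psi$ and $\psi u$ is long. So a definite proportion of $B(m)$ is long once $m\ge m_0$. Let $\psi$ run over these elements and $g$ over $B(t)$, where $t=\lfloor(n-m)/2\rfloor-c$ for a suitable constant $c$. We obtain at least $C^{-1}n^{-2}|B(t)||B(m)|$ elements of the required kind. This suffices, since $|B(n)|=O(|B(t)|^2|B(m)|)$. If $t<0$, the elements of $B(m)$ itself suffice.
\end{proof}

\section{Examples in a wreath product}\label{sec:examples}
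Let $\Phi$ be free on $a,b$. Let $H=\Phi^4\rtimes\langle\tau\rangle$, where $\tau^4=1$ and $\tau(x_1,x_2,x_3,x_4)\tau^{-1}=(x_2,x_3,x_4,x_1)$. By \cite{Br}, $H$ embeds in a mapping class group.

\begin{example}[Distant fixed points]\label{ex:distant}
This is modeled on \cite[\S3]{DM}. Generate $H$ by all $(x_1,x_2,x_3,x_4)\tau^e$ with each $x_i$ of length at most $1$. If $w$ is cyclically reduced of length $n$, then $\phi=(w,w,w^{-1},w^{-1})\tau$ has length $n$. It equals $z\tau z^{-1}$ for $z=(w^2,w,1,w)$. Every such conjugator satisfies $z_1z_3^{-1}=w^2$, so it has length at least $n$ rather than $n/2$.
\end{example}

\begin{example}[Orientability is needed]
Every element of the free group $\{(x,1,x,1)\}$ is a square in $H$, namely that of $(x,1,1,1)\tau^2$. So Theorem~\ref{thm:law} is false for the M\"obius band.
\end{example}

\begin{example}[The polynomial is needed]\label{ex:poly}
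The elements $(a,1,a^{-1},1)$ and $\tau^2$ generate an infinite dihedral group. The conjugates of $\tau^2$ fill a definite proportion of each of its balls of positive radius.
\end{example}

\section{Background}\label{sec:background}
We keep the fixed word length $|g|$ on $G$ and put $d(a,b)=|a^{-1}b|$. It is unrelated to the sets in which we count. In a proof, \emph{bounded} means bounded in terms of $S$ and the data fixed in the statement being proved.

\subsection{Hyperbolic spaces}\label{sec:hyp}
In a geodesic space we write $|x-y|$ for distance and $(x|y)_z=\frac12(|z-x|+|z-y|-|x-y|)$. Every geodesic triangle maps onto a tripod, isometrically on each side. We call the space $\delta$--hyperbolic if the fibers of these maps have diameter at most $\delta$ and if $(x|y)_z\ge\min\{(x|w)_z,(w|y)_z\}-\delta$ for all points. In that case
\[
(x|y)_z\le\dist(z,[x,y])\le(x|y)_z+\delta .
\]

\subsection{Subsurface projections}
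A \emph{domain} is a connected essential subsurface other than a pair of pants. Annuli and $S$ itself are allowed. The curve graphs $\cc(V)$ of domains are uniformly hyperbolic \cite{MM1,MM2}. A multicurve \emph{cuts} $V$ if it has nonempty projection $\pi_V$ to $\cc(V)$. Two distinct domains are disjoint unless the boundary of one cuts the other.

Every family of domains \emph{fills} a smallest essential subsurface, which may be disconnected \cite[\S2.1]{BKMM}. If each member of one family is disjoint from each member of another, then the subsurfaces they fill are disjoint.

Fix a marking $\mu$. For $a,b\in G$, let $d_V(a,b)$ be the diameter of $\pi_V(a\mu)\cup\pi_V(b\mu)$. Define $d_V(a,\sigma)$ similarly for a multicurve $\sigma$ that cuts $V$. Then $d_{gV}(ga,gb)=d_V(a,b)$. The following standard facts \cite{MM2,Be,BKMM} hold for a constant $M=M(S)$.
\begin{itemize}
\item[(P1)] $d_V(a,b)\le M\,d(a,b)+M$. Conversely, a bound on $d_V(a,b)$ for all $V$ gives a bound on $d(a,b)$. The same holds in the mapping class group of each nonannular domain.
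\item[(P2)] If $d_U(a,b)\ge M$ and $\partial U$ cuts $V$, then $d_V(a,\partial U)\le d_V(a,b)+M$.
\item[(P3)] For each $K$, only finitely many multicurves $\sigma$ satisfy $d_V(1,\sigma)\le K$ for all $V$ cut by $\sigma$.
\item[(P4)] Multicurves have projections of diameter at most $M$. If $V$ is a subdomain of a nonannular domain $Z$, then $\pi_V$ and $\pi_V\circ\pi_Z$ agree up to $M$ on markings.
\end{itemize}
Here (P1) is part of the distance formula. Fact (P2) is the bounded geodesic image theorem when $U\subset V$, and follows from Behrstock's inequality otherwise.

\subsection{Alignment and median graphs}
Following \cite{DM}, we call a triple $(a,b,c)$ in $G$ \emph{$K$--aligned} if
\[
d_V(a,b)+d_V(b,c)\le d_V(a,c)+K\quad\text{for every domain }V.
\]
Left translation preserves this condition. Moving the points a bounded distance only changes $K$ by a bounded amount. Behrstock and Minsky \cite{BM} assign to each triple a \emph{centroid} in $G$, which projects near the center of the corresponding triangle in every $\cc(V)$. By hyperbolicity and (P1), a triple $(a,b,c)$ is aligned with a bounded constant if and only if $b$ is boundedly close to its centroid.

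Bowditch showed that the centroid is a coarse median. We use this in the following form.

\begin{theorem}[Bowditch \cite{Bo2}]\label{thm:median}
For each $N$ there is a $K$ such that the following holds for every $P\subset G$ with $|P|\le N$. There are a median graph with vertex set $Q$, where $|Q|\le K$, and maps $\iota\colon P\to Q$ and $\rho\colon Q\to G$ such that
\begin{itemize}
\item $d(\rho\iota x,x)\le K$ for all $x\in P$, and
\item $(\rho u,\rho v,\rho w)$ is $K$--aligned whenever $v$ lies on a geodesic from $u$ to $w$.
\end{itemize}
\end{theorem}
The bound on $|Q|$ comes from passing to the median subalgebra generated by $\iota P$, which has at most $2^{2^N}$ elements.

We recall the basic geometry of median graphs. A \emph{wall} is an equivalence class of edges under the relation generated by being opposite in a $4$--cycle. Deleting a wall leaves two components, its \emph{sides}. A geodesic crosses each wall that separates its endpoints exactly once, and crosses no others. If $uv$ is an edge of a wall and $x$ is on the side of $u$, then $u$ lies on a geodesic from $x$ to $v$. Any two consecutive edges of a $4$--cycle form a geodesic.

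\subsection{A product of hyperbolic spaces}
\begin{theorem}[Bestvina--Bromberg--Fujiwara \cite{BBF}, Hagen--Petyt \cite{HP}]\label{thm:BBF}
There are a finite-index normal subgroup $G_0<G$, isometric actions of $G_0$ on $\delta$--hyperbolic geodesic spaces $X_1,\dots,X_I$, and $G_0$--equivariant maps $p_i\colon G\to X_i$ such that
\begin{itemize}
\item $(p_1,\dots,p_I)\colon G\to X_1\times\dots\times X_I$ is a quasi-isometric embedding, and
\item each $p_i$ sends the centroid of any triple uniformly close to the center of the image triangle.
\end{itemize}
\end{theorem}
The first property is due to \cite{BBF} and the second to \cite{HP}. The maps are defined there on a finite-index subgroup. We pass to its normal core and extend to $G$ using coset representatives.

Write $[a,b]_i$ for a geodesic from $p_i(a)$ to $p_i(b)$. By the second property, if $(a,b,c)$ is $K$--aligned then the distance from $p_i(b)$ to $[a,c]_i$ is bounded in terms of $K$.

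\subsection{Rapid decay}
\begin{theorem}[Behrstock--Minsky \cite{BM}]\label{thm:RD}
There is a polynomial $R$ such that $\|f*g\|_2\le R(n)\|f\|_2\|g\|_2$ for all $f,g\in\ell^2(G)$ with $f$ supported on elements of length at most $n$.
\end{theorem}
For finite sets $U,V\subset G$ we have $|U||V|=\|1_U*1_V\|_1\le|UV|^{1/2}\|1_U*1_V\|_2$. So, as observed by Sapir \cite{Sa}, if the elements of $U$ have length at most $n$ then
\begin{equation}\label{eq:expand}
|U|\,|V|\le R(n)^2\,|UV|.
\end{equation}

\section{Preliminaries -- intervals and rectangles}\label{sec:prelim}

\subsection{Intervals}
\begin{lemma}\label{lem:interval}
For each $K$ there is a $C$ such that, for every $W\in G$, at most $C(1+|W|)^I$ elements $b$ make $(1,b,W)$ a $K$--aligned triple.
\end{lemma}
\begin{proof}
Each $p_i(b)$ is boundedly close to a point of a fixed geodesic $[1,W]_i$ at integer distance from $p_i(1)$. There are $O(1+|W|)$ such points. By Theorem~\ref{thm:BBF}, two elements that give the same point for every $i$ are boundedly close.
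\end{proof}
A sharper bound appears in \cite{BM}, but any polynomial will do.

\subsection{Rectangles}
We next show that opposite sides of a coarse rectangle represent nearly the same group element. This is a consequence of the familiar description of product regions \cite{BKMM}.

\begin{lemma}\label{lem:support}
Fix $T\ge M$. For $b\in G$ let $Y$ be the subsurface filled by $\cU=\{U\mid d_U(1,b)>T\}$. Then $b$ is boundedly close to a mapping class supported in $Y$.
\end{lemma}
\begin{proof}
This is trivial if $Y=S$ and follows from (P1) if $\cU$ is empty. Otherwise let $\sigma$ be the multicurve $\partial Y$.

Let $V$ be a domain cut by $\sigma$. It is neither contained in $Y$ nor disjoint from $Y$. Hence $V\notin\cU$, and some $U\in\cU$ neither contains $V$ nor is disjoint from it. So $\partial U$ cuts $V$, and (P2) gives $d_V(1,\partial U)\le T+M$. Since $\sigma\cup\partial U$ is a multicurve, both $d_V(1,\sigma)$ and $d_V(b,\sigma)$ are bounded.

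By (P3), $\sigma$ and $b^{-1}\sigma$ lie in a finite set that depends only on $T$. Thus $b$ is boundedly close to $\Stab(\sigma)$. The classes supported in single components of $S\setminus\sigma$, which include the twists about $\sigma$, generate a finite-index subgroup of $\Stab(\sigma)$. So $b$ is boundedly close to a product $b'=f\prod_Zf_Z$. Here $f$ is supported in $Y$, the index $Z$ runs over the components of $S\setminus\sigma$ that are not components of $Y$, and $f_Z$ is supported in $Z$.

No subdomain $V$ of such a $Z$ belongs to $\cU$, so $d_V(1,b')$ is bounded. The restriction of $b'$ to $Z$ is that of $f_Z$. By (P4) and (P1), it lies in a finite subset of $\Mod(Z)$ that depends only on $T$ and $Z$. (This is automatic if $Z$ is a pair of pants.) The kernel of $\Stab(\sigma)\to\Mod(S\setminus\sigma)$ consists of the multitwists about $\sigma$ \cite[Proposition 3.20]{FM}. Hence $\prod_Zf_Z=tu$, where $t$ is such a multitwist and $|u|$ is bounded. The class $ft$ is supported in $Y$ and is boundedly close to $b$.
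\end{proof}

\begin{proposition}\label{prop:rectangle}
Fix $K$. Suppose that $(a,b,c)$, $(b,c,e)$, $(c,e,a)$ and $(e,a,b)$ are $K$--aligned. Then $e^{-1}c=x\,(a^{-1}b)\,y$ with $|x|$ and $|y|$ bounded.
\end{proposition}
\begin{proof}
We may assume $a=1$. Fix a domain $V$ and abbreviate $d_V(u,v)$ to $uv$. Up to bounded error, alignment says that
\[
ab+bc=ac=ae+ec\qquad\text{and}\qquad bc+ce=be=ba+ae.
\]
Thus $ab=ec$, $ae=bc$ and $ac+be=2(ab+ae)$, up to bounded error. Hyperbolicity gives $ac+be\le\max\{ab+ec,\ ae+bc\}$ up to bounded error. So there is a bounded $K_1$ such that for every $V$
\begin{equation}\label{eq:rect}
\begin{gathered}
|d_V(a,b)-d_V(e,c)|\le K_1,\qquad|d_V(a,e)-d_V(b,c)|\le K_1,\\
\min\{d_V(a,b),d_V(a,e)\}\le K_1.
\end{gathered}
\end{equation}

Put $T=3K_1+2M$, $\cU=\{U\mid d_U(a,b)>T\}$ and $\cV=\{V\mid d_V(a,e)>T\}$. By \eqref{eq:rect} no domain is in both families. We claim that each $U\in\cU$ is disjoint from each $V\in\cV$. If not, we may assume by symmetry that $\partial U$ cuts $V$. Both $d_U(a,b)$ and $d_U(e,c)$ are at least $M$, whereas $d_V(a,b)\le K_1$ and $d_V(e,c)\le2K_1$. So (P2) gives
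\[
d_V(a,e)\le d_V(a,\partial U)+d_V(e,\partial U)\le3K_1+2M=T,
\]
a contradiction.

By Lemma~\ref{lem:support}, $b$ and $e$ are boundedly close to classes $f$ and $g$ supported in the disjoint subsurfaces filled by $\cU$ and $\cV$. These classes commute. Moreover $f$ preserves each member of $\cV$, and $g$ preserves each member of $\cU$.

We compare $c$ with $fg$. If $V\notin\cV$ then $f^{-1}V\notin\cV$, so $d_V(f,fg)=d_{f^{-1}V}(1,g)$ is bounded. So are $d_V(f,b)$ and, by \eqref{eq:rect}, $d_V(b,c)$. Hence $d_V(fg,c)$ is bounded. In the same way $d_V(gf,c)$ is bounded if $V\notin\cU$. Every domain falls under one of these two cases, so $d(fg,c)$ is bounded by (P1).

Now write $b=fu_1$, $e=gu_2$ and $c=gfu_3$ with the $|u_i|$ bounded. Then $e^{-1}c=u_2^{-1}\,b\,u_1^{-1}u_3$.
\end{proof}

\section{Covering geodesics twice}\label{sec:twice}

\subsection{Polygons and cut systems}
We begin with two lemmas about a $\delta$--hyperbolic geodesic space $X$.

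\begin{lemma}\label{lem:polygon}
Consider a closed geodesic polygon in $X$ with $N\ge3$ sides. Parameterize each side by arclength, with any origin, in the direction of the polygon. There are numbers $c(\sigma,\sigma')$, indexed by pairs of sides, with the following property. For each side $\sigma$ and each parameter $s$ of $\sigma$ there is a side $\sigma'\ne\sigma$ such that $s'=c(\sigma,\sigma')-s$ is a parameter of $\sigma'$ and $|\sigma(s)-\sigma'(s')|\le N\delta$.
\end{lemma}
\begin{proof}
Triangulate an abstract $N$--gon by diagonals, and realize these by geodesics. In each triangle the tripod map matches every point of a side with a point of another side. This moves the point by at most $\delta$. For each pair of sides the matching is an isometry between subsegments that reverses the boundary orientation of the triangle.

Start at $\sigma(s)$ and follow these matchings across diagonals. The dual graph is a tree, so we visit each triangle at most once and stop on a side $\sigma'\ne\sigma$. The sequence of triangles, and hence the formula for the composite isometry, depends only on $\sigma$ and $\sigma'$. If there are $q$ triangles, the orientation is reversed $q$ times inside triangles and $q-1$ times across diagonals. So the composite has the form $s\mapsto c-s$.
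\end{proof}

Let $E$ be a compact connected oriented surface with nonempty boundary, other than a disk, and let $\pi_1E$ act on $X$ by isometries. Let $f\colon\partial\widetilde E\to X$ be an equivariant map defined on the boundary lines of the universal cover. A \emph{cut system} is a family of disjoint properly embedded arcs that cuts $E$ into one disk. It has $1-\chi(E)$ arcs, and their lifts cut $\widetilde E$ into disks, which we call \emph{tiles}.

The \emph{length} of an arc is $|f(u)-f(v)|$, where $u$ and $v$ are the endpoints of a lift. A cut system is \emph{short} if its total length is within $1$ of the infimum over all cut systems.

\begin{lemma}\label{lem:cut}
Let $D$ be a tile of a short cut system, and let $u,v$ be the endpoints of a lifted arc in $\partial D$. Let $\zeta\in D\cap\partial\widetilde E$ be a point that is not an endpoint of a lifted arc. If $f(\zeta)$ is within $K$ of $[f(u),f(v)]$, then it is within $2K+1$ of $f(u)$ or of $f(v)$.
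\end{lemma}
\begin{proof}
Let $\alpha$ be the arc of the system that lifts to the one from $u$ to $v$. Cutting $E$ along the other arcs gives an annulus, obtained from $D$ by gluing its two copies of $\alpha$. The points $u$ and $v$ lie on different boundary components of this annulus. Suppose that $\zeta$ lies on the component of $v$; the other case is symmetric.

A chord of $D$ from $\zeta$ to $u$ crosses the annulus. Replacing $\alpha$ by this chord therefore gives another cut system, so $|f(\zeta)-f(u)|\ge|f(u)-f(v)|-1$. By hypothesis
\[
|f(\zeta)-f(u)|+|f(\zeta)-f(v)|\le|f(u)-f(v)|+2K.
\]
Subtracting gives $|f(\zeta)-f(v)|\le2K+1$.
\end{proof}

\subsection{Windows}
Let $w$ be a word of length $n\ge1$ in a finite alphabet $A\subset G$. Write $w(t)\in G$ for the product of its first $t$ letters, and call $w(n)$ the \emph{value} of $w$. A \emph{subdivision} of $w$ is a sequence of integers
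\[
0=t_0=t_1<t_2<\dots<t_{q-1}=t_q=n.
\]
Its \emph{windows} are the $q$ intervals $[t_{r-1},t_r]$. The first and last are degenerate, so that each of $t_1,\dots,t_{q-1}$ has a window on either side.

The \emph{value} of a window $[t,t']$ is $w(t)^{-1}w(t')$. A \emph{copy} of the window is a pair $(gw(t),gw(t'))$ with $g\in G$, and the copy is \emph{standard} if $g=1$. Windows are distinguished by their positions and by the index of the word they belong to, even when their values agree. Each copy remembers its window.

\begin{proposition}\label{prop:twice}
Fix $F$ and a finite set $A\subset G$. There is a $K$ such that the following holds for all nonempty words $w_1,\dots,w_k$ in $A$ whose values $(\phi_1,\dots,\phi_k)$ bound $F$. There are subdivisions of the words, and a family $\cP$ of at most $K$ copies of windows containing all standard copies, with this property.

For all $i\le I$ and $j\le k$ there is a geodesic $\gamma_{ij}=[1,\phi_j]_i$ such that every point of $\gamma_{ij}$, outside a set of length at most $K$, is within $K$ of both $[a,b]_i$ and $[a',b']_i$ for copies $(a,b),(a',b')\in\cP$ of two different windows.
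\end{proposition}
\begin{proof}
If $F$ is a disk then $\phi_1=1$ and there is nothing to prove, so assume it is not. For each pair $(i,j)$ we will choose boundedly many cut times and boundedly many elements of $G$. At the end we subdivide the words at all chosen times. We let $\cP$ consist of the standard copies and their translates by all chosen elements. Now fix $i$ and $j$.

\emph{Step 1: polygons.} Let $\varrho\colon\pi_1F\to G$ show that the tuple bounds $F$. Mark a point on each boundary component. The lifts of these points divide $\partial\widetilde F$ into \emph{segments}, and $\pi_1F$ acts simply transitively on the segments over each $\partial_l$.

For each $l$ choose a segment over $\partial_l$. Let $\beta_l\in\pi_1F$ carry it to the next segment in the boundary orientation, and write $\varrho(\beta_l)=g_l\phi_lg_l^{-1}$. After conjugating $\varrho$ we may assume $g_j=1$. Give the translate of the chosen segment by $\beta\in\pi_1F$ the label $(\varrho(\beta)g_l,\,l)$. Then a segment labeled $(g,l)$ is followed by one labeled $(g\phi_l,l)$. Let $e_0$ be the chosen segment over $\partial_j$, which has label $(1,j)$.

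Let $E\to F$ be the cover with fundamental group $\varrho^{-1}(G_0)$. Its degree is at most $[G:G_0]$, and $\pi_1E$ acts on $X_i$. Since $p_i$ is $G_0$--equivariant, there is a $\pi_1E$--equivariant map $f$ from $\partial\widetilde E=\partial\widetilde F$ to $X_i$ that sends each segment labeled $(g,l)$ at constant speed onto a geodesic $[g,g\phi_l]_i$. Put $\gamma_{ij}=f(e_0)$.

Choose a short cut system for $E$. The interior of $e_0$ embeds in $E$, so boundedly many tiles cover $e_0$. Each of these tiles gives a closed geodesic polygon in $X_i$, oriented as the boundary of the tile. Its \emph{boundary sides} are $f$--images of pieces of segments. Its \emph{arc sides} are geodesics joining the images of the endpoints of lifted arcs. The number of sides is at most a bounded $N$.

A boundary side inherits a label $(g,l)$, and we parameterize it by distance from $p_i(g)$. This agrees with the direction of the polygon because $E$ is oriented. The elements $g$ that occur in these labels are our chosen elements.

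\emph{Step 2: the second passage.} Let $z=f(\zeta)$, where $\zeta\in e_0$ is not an endpoint of a lifted arc. Then $z=\sigma(s)$ for a boundary side $\sigma$ coming from $e_0$. Lemma~\ref{lem:polygon} gives a point $z'=\sigma'(s')$ within $N\delta$ of $z$, where $s+s'=c(\sigma,\sigma')$.

If $\sigma'$ is an arc side, then Lemma~\ref{lem:cut} puts $z$ within $2N\delta+1$ of a vertex of one of the polygons. Such points form a subset of $\gamma_{ij}$ of bounded length, and we discard them. So we may assume that $\sigma'$ is a boundary side, with label $(g,l)$.

The final subdivisions will have boundedly many windows. So by Lemma~\ref{lem:polygon}, if $t\le t'$ are cut times of $w_l$, then $[gw_l(t),gw_l(t')]_i$ lies in a bounded neighborhood of the geodesics of the $g$--translates of the windows between them. In particular $z$ is near the geodesic of a standard copy of a window of $w_j$, and $z'$ is near that of a copy of a window of $w_l$. If $l\ne j$ these windows are different and we are done.

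\emph{Step 3: separating the two passages.} Suppose $l=j$, and write $w=w_j$ and $c=c(\sigma,\sigma')$. Define
\[
\theta(t)=\big(p_i(w(t))\,\big|\,p_i(\phi_j)\big)_{p_i(1)},\qquad
\theta'(t)=\big(p_i(gw(t))\,\big|\,p_i(g\phi_j)\big)_{p_i(g)}.
\]
When $t$ increases by $1$, each function changes by at most a constant $L$ that depends only on $A$. Their sum is $0$ at the start of $w$. At the end of $w$ it is the total length of $[1,\phi_j]_i$ and $[g,g\phi_j]_i$, which is at least $s+s'=c\ge0$. So there is a time $t$ with
\[
|\theta(t)+\theta'(t)-c|\le L.
\]
This condition depends on the pair $(\sigma,\sigma')$ but not on $z$. We choose one such cut time of $w_j$ for each pair that arises.

If $s\le\theta(t)$, then $s'\ge\theta'(t)-L$. By thinness of triangles, $z$ is within $\delta$ of $[1,w(t)]_i$, and $z'$ is within $\delta+L$ of $[gw(t),g\phi_j]_i$.

If $s>\theta(t)$, then $s'<\theta'(t)+L$. Now $z$ is within $\delta$ of $[w(t),\phi_j]_i$, and $z'$ is within $\delta+L$ of $[g,gw(t)]_i$.

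In either case $z$ is boundedly close to the geodesic of a copy in $\cP$ of a window before the cut, and to that of a copy in $\cP$ of a window after the cut. These windows are different.
\end{proof}

\section{Building paired tuples}\label{sec:paired}

\begin{definition}
An element $s\in G$ is a \emph{$K$--factor} of $W\in G$ if $s=x\,b^{-1}c\,y$, where $|x|,|y|\le K$ and the triples $(1,b,W)$ and $(1,c,W)$ are $K$--aligned.
\end{definition}
By Lemma~\ref{lem:interval}, $W$ has at most $C(1+|W|)^{2I}$ such factors, where $C$ depends only on $K$ and $S$.

\begin{definition}\label{def:paired}
A tuple $(W_1,\dots,W_N)\in G^N$ is \emph{$K$--paired} if there are elements $s_1,\dots,s_r\in G$, with $0\le r\le K$, and sets $E_1,\dots,E_N\subset\{1,\dots,r\}$ such that:
\begin{enumerate}
\item each index $e$ belongs to $E_\nu$ for at least two values of $\nu$;
\item if $e\in E_\nu$, then $s_e$ is a $K$--factor of $W_\nu$;
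\item $W_\nu$ is a product of at most $K$ elements, each of which has length at most $K$ or equals $s_e^{\pm1}$ for some $e\in E_\nu$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:structure}
Fix $F$ and a finite set $A\subset G$. There is a $K'$ such that any nonempty words $w_1,\dots,w_k$ in $A$ whose values bound $F$ can be subdivided into a total of at most $K'$ windows whose values form a $K'$--paired tuple.
\end{theorem}
\begin{proof}
Take the constant $K$, the subdivisions and the family $\cP$ from Proposition~\ref{prop:twice}. Let $W_1,\dots,W_N$ be the values of the windows. Apply Theorem~\ref{thm:median} to the set $P$ of endpoints of the copies in $\cP$. We obtain $Q$, $\iota$ and $\rho$ with bounded constants. Say that a copy $(a,b)\in\cP$ \emph{crosses} a wall if the wall separates $\iota a$ from $\iota b$.

For each wall $e$, orient all of its edges from one side to the other. Choose one edge $u_0v_0$ and set $s_e=(\rho u_0)^{-1}\rho v_0$. Any other edge $uv$ of $e$ is joined to this one by a chain of boundedly many $4$--cycles. Proposition~\ref{prop:rectangle} applies to the image of each $4$--cycle. Hence
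\begin{equation}\label{eq:wall}
(\rho u)^{-1}\rho v=x\,s_e\,y\qquad\text{with $|x|$ and $|y|$ bounded.}
\end{equation}

\begin{claim}
There is a bounded $T$ such that the following holds. If $|s_e|>T$ and a standard copy crosses $e$, then $e$ is crossed by copies in $\cP$ of two different windows.
\end{claim}
\begin{proof}[Proof of Claim]
Suppose the standard copy comes from $w_j$. The standard copies of the windows of $w_j$ form a chain from $1$ to $\phi_j$. If $e$ does not separate $\iota1$ from $\iota\phi_j$, then an even number of them cross $e$, and we are done.

Otherwise a geodesic from $\iota1$ to $\iota\phi_j$ contains an edge $uv$ of $e$. Choose $i$ to maximize the distance $D$ between $y=p_i(\rho u)$ and $y'=p_i(\rho v)$. By \eqref{eq:wall} and Theorem~\ref{thm:BBF}, we can make $D$ as large as we wish by increasing $T$. Below, $O(1)$ denotes a bounded quantity that does not depend on $T$.

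The triples $(1,\rho u,\phi_j)$ and $(1,\rho v,\phi_j)$ are aligned with a bounded constant. So $y$ and $y'$ are within $O(1)$ of the endpoints of a subsegment of $\gamma_{ij}$, which has length $D+O(1)$. For large $D$, the middle third of this subsegment contains a point $z$ outside the exceptional set of Proposition~\ref{prop:twice}. Both $|z-y|$ and $|z-y'|$ are at most $2D/3+O(1)$.

It suffices to show that every $(a,b)\in\cP$ with $\dist(z,[a,b]_i)\le K$ crosses $e$. Suppose instead that $\iota a$ and $\iota b$ are both on the side of $u$; the side of $v$ is symmetric. Then $(a,\rho u,\rho v)$ and $(b,\rho u,\rho v)$ are aligned with a bounded constant. So $(p_i(a)|y)_{y'}$ and $(p_i(b)|y)_{y'}$ are both at least $D-O(1)$. Hence
\[
D-O(1)\le(p_i(a)|p_i(b))_{y'}\le\dist(y',[a,b]_i)\le\tfrac23D+O(1)+K.
\]
This is impossible for large $D$.
\end{proof}

As indices we take the walls $e$ with $|s_e|>T$ that are crossed by some standard copy. There are boundedly many. Let $E_\nu$ consist of those that are crossed by some copy in $\cP$ of the $\nu$th window. The claim gives condition (1) of Definition~\ref{def:paired}.

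For (2), let $(a,b)$ be a copy of the $\nu$th window that crosses $e$, so that $a^{-1}b=W_\nu$. A geodesic from $\iota a$ to $\iota b$ contains an edge $uv$ of $e$. The triples $(a,\rho u,b)$ and $(a,\rho v,b)$ are aligned with a bounded constant. Translating by $a^{-1}$ and using \eqref{eq:wall} shows that $s_e$ is a factor of $W_\nu$, with a bounded constant.

For (3), let $(a,b)$ be the standard copy of the $\nu$th window, and let $u_0,\dots,u_q$ be a geodesic from $\iota a$ to $\iota b$. Then $q$ is bounded and
\[
W_\nu=\big(a^{-1}\rho u_0\big)\big((\rho u_0)^{-1}\rho u_1\big)\cdots\big((\rho u_{q-1})^{-1}\rho u_q\big)\big((\rho u_q)^{-1}b\big).
\]
The two outer terms have bounded length. By \eqref{eq:wall}, each inner term has the form $xs_e^{\pm1}y$ with $|x|$ and $|y|$ bounded, where either $|s_e|\le T$ or $e\in E_\nu$.
\end{proof}

\section{Counting with paired tuples}\label{sec:count}
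The next lemma is a case of Finner's inequality \cite{Fi}, the functional form of the inequalities of Loomis--Whitney and Shearer. For $\mathbf s\in G^r$ and $E\subset\{1,\dots,r\}$, let $\mathbf s_E\in G^E$ be the restriction of $\mathbf s$.

\begin{lemma}\label{lem:finner}
Suppose that each index in $\{1,\dots,r\}$ belongs to $E_\nu$ for at least two values of $\nu$. Then all nonnegative functions $H_\nu$ on $G^{E_\nu}$ satisfy
\[
\sum_{\mathbf s\in G^r}\prod_\nu H_\nu(\mathbf s_{E_\nu})\le\prod_\nu\|H_\nu\|_2 .
\]
\end{lemma}
\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. At least two of the functions depend on $s_r$. By Cauchy--Schwarz and the inequality $\|\cdot\|_\infty\le\|\cdot\|_2$,
\[
\sum_{s_r}\ \prod_{\nu:\,r\in E_\nu}H_\nu\ \le\prod_{\nu:\,r\in E_\nu}\Big(\sum_{s_r}H_\nu^2\Big)^{1/2}.
\]
The functions on the right do not depend on $s_r$ and have the same $\ell^2$--norms as the $H_\nu$. Now apply the induction hypothesis.
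\end{proof}

\begin{proposition}\label{prop:count}
For all $K$ and $N$ there is a $C$ such that the following holds. If $f_1,\dots,f_N$ are nonnegative functions on $G$ supported on elements of length at most $n$, then
\[
\sum_{(W_1,\dots,W_N)\ K\text{--paired}}\ \prod_\nu f_\nu(W_\nu)\ \le\ C(1+n)^C\prod_\nu\|f_\nu\|_2.
\]
\end{proposition}
\begin{proof}
There are boundedly many choices for $r$ and the sets $E_\nu$, so we may fix them. For $W\in G$ and $\mathbf t\in G^{E_\nu}$, write $W\sim\mathbf t$ if conditions (2) and (3) of Definition~\ref{def:paired} hold for the index $\nu$ with $W_\nu=W$ and $\mathbf s_{E_\nu}=\mathbf t$.

By (3), each $\mathbf t$ is related to at most $C_1$ elements $W$. By (2), each $W$ of length at most $n$ is related to at most $C_2(1+n)^{2IK}$ tuples $\mathbf t$. Here $C_1$ and $C_2$ are bounded. Put $H_\nu(\mathbf t)=\sum_{W\sim\mathbf t}f_\nu(W)$. Then
\[
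\|H_\nu\|_2^2\le C_1\sum_{\mathbf t}\sum_{W\sim\mathbf t}f_\nu(W)^2\le C_1C_2(1+n)^{2IK}\|f_\nu\|_2^2.
\]
The sum in the statement is at most $\sum_{\mathbf s}\prod_\nu H_\nu(\mathbf s_{E_\nu})$, so Lemma~\ref{lem:finner} finishes the proof.
\end{proof}

\section{The upper bounds}\label{sec:upper}
In this section the constant $C$ may change from line to line. It never depends on the lengths of the words.

\begin{proof}[Proof of Theorem~\ref{thm:law}]
Let $A=\bigcup_jA_j$. For each tuple being counted, choose words $w_j$ of length $n_j$ in $A_j$ with values $\phi_j$. Subdivide them as in Theorem~\ref{thm:structure}. There are at most $Cn^C$ possibilities for the list of subdivisions, so we may fix one.

Suppose that the $\nu$th window has length $m_\nu$ and belongs to $w_{j(\nu)}$. Its value lies in $U_\nu=A_{j(\nu)}^{m_\nu}$, where $A_j^0=\{1\}$. The elements of $U_\nu$ have length at most $Cn$. The values of the windows determine $(\phi_1,\dots,\phi_k)$ and form a $K'$--paired tuple. Apply Proposition~\ref{prop:count} to the indicator functions of the $U_\nu$. It shows that there are at most $Cn^C\prod_\nu|U_\nu|^{1/2}$ such tuples.

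For each $j$, the product in order of the sets $U_\nu$ with $j(\nu)=j$ is $A_j^{n_j}$. Boundedly many applications of \eqref{eq:expand} therefore give
\[
\prod_{\nu:\,j(\nu)=j}|U_\nu|\le Cn^C|A_j^{n_j}|.
\]
The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:classes} and \ref{cor:interpolate}]
A pair $(\phi,\psi^{-1})$ bounds the annulus exactly when $\phi$ and $\psi$ are conjugate. Apply Theorem~\ref{thm:law} with $A_1=A$ and $A_2=A^{-1}$. For $1\le m\le n$ we get
\[
\sum_\cK|\cK\cap A^n|\,|\cK\cap A^m|\le Cn^C|A^n|^{1/2}|A^m|^{1/2}.
\]
The case $m=n$ is the inequality in Corollary~\ref{cor:classes}, and its last assertion follows by Cauchy--Schwarz.

For $A=B(1)$, the left side is at least the number of elements of $B(n)$ that are conjugate into $B(m)$. Together with Theorem~\ref{thm:lower}(2), this proves Corollary~\ref{cor:interpolate}.
\end{proof}

To treat the first three sets in Theorem~\ref{thm:main} we must count their conjugacy classes.

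\begin{lemma}\label{lem:zero}
The elements of length at most $n$ that have no pseudo-Anosov component lie in at most $C(1+n)^{\xi(S)}$ conjugacy classes.
\end{lemma}
\begin{proof}
Let $\phi$ be such an element. After conjugating, we may assume that its canonical reducing system $\sigma$, which may be empty, belongs to a fixed finite list. Let $\Delta$ be the group generated by the twists $T_\alpha$ with $\alpha\in\sigma$.

The group $\Stab(\sigma)/\Delta$ has finite index in $\Mod(S\setminus\sigma)$. The latter is a product of wreath products of mapping class groups by symmetric groups. Mapping class groups have finitely many conjugacy classes of finite-order elements \cite[Chapter 7]{FM}. This property passes to such products and to finite-index subgroups. The image of $\phi$ has finite order. So $\phi$ is conjugate to $\psi t$, where $\psi$ belongs to a fixed finite subset of $\Stab(\sigma)$ and $t=\prod_\alpha T_\alpha^{k_\alpha}$.

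Conjugating $\psi t$ by $T_\alpha$ multiplies $t$ by $T_{\psi^{-1}\alpha}T_\alpha^{-1}$. So the class of $\psi t$ depends only on $\psi$ and on the sums $k_O=\sum_{\alpha\in O}k_\alpha$ over the $\psi$--orbits $O$ in $\sigma$. There are at most $\xi(S)$ orbits.

Choose a bounded $q\ge1$ with $\psi^q\in\Delta$. Then $(\psi t)^q$ is a multitwist, and its exponent at $\alpha\in O$ is $qk_O/|O|+O(1)$. The absolute value of this exponent is the stable translation length on the curve graph of the annulus about $\alpha$ \cite{MM2}. By (P1), it is at most $M$ times the stable word length of $(\psi t)^q$. Stable word length is a conjugacy invariant, so this is at most $Mqn$. Hence $|k_O|\le C(1+n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Remark~\ref{rem:subgroups}]
Let $A=B(1)$, so that $B(n)=A^n$. In cases (1)--(4), the set $\cZ\cap B(n)$ meets at most $Cn^C$ conjugacy classes, by Lemma~\ref{lem:zero}. So the upper bound follows from Corollary~\ref{cor:classes}. In case (5) it is Theorem~\ref{thm:law} for the surface of genus $q$ with one boundary component. None of this requires $A$ to generate $G$.

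By Theorem~\ref{thm:lower}(1), the lower bound holds once $\cZ$ contains an infinite conjugacy class. An element of $G$ with finite class commutes with a power of each Dehn twist. It therefore fixes every curve, and so it is central since $\xi(S)\ge2$. It remains to find a noncentral element in each $\cZ$.

This is clear except in case (1). There we may use a rotation of order $2$ that preserves the punctures, unless $G$ has nontrivial center. That happens only for the twice-punctured torus and the closed surface of genus $2$ \cite{FM}. In these cases the center has order $2$, and we use an element of order $3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
Let $w_1,\dots,w_k$ be independent random words of length $n$ whose letters are independent with law $\eta$. If their values bound $F$, then for one of at most $Cn^C$ lists of subdivisions the values of the windows are $K'$--paired. For a fixed list these values are independent, with laws $\eta^{*m_\nu}$, where $\sum_\nu m_\nu=kn$.

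The sequence $\eta^{*2m}(1)$ is supermultiplicative, so $\|\eta^{*m}\|_2=\eta^{*2m}(1)^{1/2}\le r^m$. By Proposition~\ref{prop:count}, the probability of bounding $F$ is therefore at most $Cn^Cr^{kn}$.

For $k=1$ this is the required bound in case (5). For the annulus it says that $\sum_\cK\eta^{*n}(\cK)^2\le Cn^Cr^{2n}$. Cases (1)--(4) follow from this and Lemma~\ref{lem:zero}.

Finally, suppose that $\psi\in\cZ$ and $\eta^{*l}(\psi)>0$. Then $\eta^{*(2n+l)}(\cZ)\ge\eta^{*2n}(1)\,\eta^{*l}(\psi)$, so the upper limit is at least $r$.
\end{proof}

\begin{remark}\label{rem:geometric}
Suppose $\Gamma<G$ acts properly and coboundedly on a geodesic space. Let $B(n)$ be the set of elements that move a base point by at most $n$. Following geodesics, we can write each element of $B(n)$ as a word of length $n$ in a fixed finite alphabet, so that every subword of length $m$ has value in $B(m+c)$ for a constant $c$. The proof of Theorem~\ref{thm:law} applies with $U_\nu=B(m_\nu+c)$, since enlarging a radius by a constant multiplies the size of a ball by a bounded factor. So the square-root law holds for these balls too.
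\end{remark}

\begin{thebibliography}{BKMM}

\bibitem[ABEM]{ABEM} J. Athreya, A. Bufetov, A. Eskin and M. Mirzakhani, \emph{Lattice point asymptotics and volume growth on Teichm\"uller space}, Duke Math. J. 161 (2012).

\bibitem[ACT]{ACT} G. Arzhantseva, C. Cashen and J. Tao, \emph{Growth tight actions}, Pacific J. Math. 278 (2015).

\bibitem[BBF]{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).

\bibitem[Be]{Be} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

\bibitem[BKMM]{BKMM} J. Behrstock, B. Kleiner, Y. Minsky and L. Mosher, \emph{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).

\bibitem[BM]{BM} J. Behrstock and Y. Minsky, \emph{Centroids and the rapid decay property in mapping class groups}, J. Lond. Math. Soc. 84 (2011).

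\bibitem[Bo1]{Bo1} B. Bowditch, \emph{Tight geodesics in the curve complex}, Invent. Math. 171 (2008).

\bibitem[Bo2]{Bo2} B. Bowditch, \emph{Coarse median spaces and groups}, Pacific J. Math. 261 (2013).

\bibitem[Br]{Br} M. Bridson, \emph{On the subgroups of right-angled Artin groups and mapping class groups}, Math. Res. Lett. 20 (2013).

\bibitem[CCN]{CCN} R. Chakraborty, I. Choi and B. Nag, \emph{Counting elements and conjugacy classes of fixed genus in hyperbolic groups}, arXiv:2611.25330.

\bibitem[Ch]{Ch} I. Choi, \emph{Counting pseudo-Anosovs as weakly contracting isometries}, arXiv preprint (2024).

\bibitem[Cu]{Cu} M. Culler, \emph{Using surfaces to solve equations in free groups}, Topology 20 (1981).

\bibitem[DM]{DM} S. Dowdall and H. Masur, \emph{Counting mapping classes by Nielsen--Thurston type}, arXiv preprint (2023).

\bibitem[DY]{DY} L. Ding and W. Yang, \emph{Growth gaps and exponential genericity in acylindrically hyperbolic groups}, arXiv:2607.25578.

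\bibitem[Fi]{Fi} H. Finner, \emph{A generalization of H\"older's inequality and some probability inequalities}, Ann. Probab. 20 (1992).

\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Ha1]{Ha1} J. Han, \emph{Growth rate of Dehn twist lattice points in Teichm\"uller space}, arXiv preprint.

\bibitem[Ha2]{Ha2} J. Han, \emph{Growth of pseudo-Anosov conjugacy classes in Teichm\"uller space}, arXiv preprint.

\bibitem[HP]{HP} M. Hagen and H. Petyt, \emph{Projection complexes and quasimedian maps}, Algebr. Geom. Topol. 22 (2022).

\bibitem[Ma]{Ma} J. Maher, \emph{Asymptotics for pseudo-Anosov elements in Teichm\"uller lattices}, Geom. Funct. Anal. 20 (2010).

\bibitem[MM1]{MM1} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999).

\bibitem[MM2]{MM2} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. 10 (2000).

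\bibitem[Ol]{Ol} A. Yu. Ol'shanskii, \emph{Diagrams of homomorphisms of surface groups}, Siberian Math. J. 30 (1989).

\bibitem[PP]{PP} J. Parkkonen and F. Paulin, \emph{On the hyperbolic orbital counting problem in conjugacy classes}, Math. Z. 279 (2015).

\bibitem[Sa]{Sa} M. Sapir, \emph{The rapid decay property and centroids in groups}, J. Topol. Anal. 7 (2015).

\bibitem[Wi]{Wi} M. Wicks, \emph{Commutators in free products}, J. London Math. Soc. 37 (1962).

\end{thebibliography}

\end{document}
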